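\documentclass[11pt,letterpaper]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Bad}{\mathcal{E}}
\newcommand{\OhT}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wb}{\overline{W}}

\title{Alphabet-Free Identity Testing of Joint Distributions\\
using $\widetilde\Theta(\sqrt n/\epsilon^2)$ Subcube Conditional Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of testing whether an unknown distribution over $\Sigma^n$
equals a known one, given samples conditioned on product sets
$A_1\times\dots\times A_n$. Bhattacharyya and Chakraborty solved it with
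$\OhT(n^2/\epsilon^2)$ samples for every alphabet. Later improvements depend on
$|\Sigma|$ or restrict the known distribution.

We show that $\OhT(\sqrt n/\epsilon^2)$ samples suffice for every known
distribution over every finite alphabet, with no dependence on $|\Sigma|$. This
matches the lower bound for the uniform distribution over $\{0,1\}^n$, up to
polylogarithmic factors in $n/\epsilon$. The bound holds even in Hellinger
distance, and the tester makes its queries in two batches.

The proof uses a random restriction that hashes each coordinate at its own
speed, together with a chain rule for this restriction.
\end{abstract}

\section{Introduction}

\textsc{Property Testing of Distributions.} An identity tester receives a
description of a distribution $q$ and samples from a distribution $p$. It must
decide whether $p=q$ or $p$ is $\epsilon$-far from $q$. Over a domain $\Omega$
this takes $\Theta(\sqrt{|\Omega|}/\epsilon^2)$ independent samples
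\cite{Pan,VV}, which is exponential in the dimension when $\Omega=\Sigma^n$.

\subsection*{Conditional Sampling}

In the model of Chakraborty et al.~\cite{CFGM} and Canonne, Ron and
Servedio~\cite{CRS}, the tester may condition $p$ on any subset of the domain.
The size of the domain then becomes irrelevant for identity testing, and
$\OhT(1/\epsilon^2)$ samples suffice \cite{FJOPS}.

\subsubsection*{Testing Joint Distributions: Subcube Conditioning}

Bhattacharyya and Chakraborty~\cite{BC} allowed only conditions
$A_1\times\dots\times A_n$ with $A_i\subseteq\Sigma$. Their identity tester uses
$\OhT(n^2/\epsilon^2)$ samples, whatever $q$ and $\Sigma$ are. Canonne et
al.~\cite{CCKLW} obtained $\OhT(\sqrt n/\epsilon^2)$ for the uniform distribution
over $\{0,1\}^n$. They left open the extension to arbitrary known distributions
and arbitrary product domains.

\subsection{Our Results}

We obtain the square-root bound in the full generality of \cite{BC}.

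\begin{theorem}[Informal]
For every finite set $\Sigma$ and every known distribution $q$ over $\Sigma^n$,
identity to $q$ can be tested with $\OhT(\sqrt n/\epsilon^2)$ subcube conditional
samples, in total variation distance and in Hellinger distance.
\end{theorem}

Here $\OhT$ hides only a fixed power of $\log(2n/\epsilon)$. The formal statement
is Theorem~\ref{thm:main}.

The bound is optimal up to this factor whenever $|\Sigma|\ge2$ and $\epsilon$ is
below an absolute constant. Indeed, testing uniformity of a product distribution
over $\{0,1\}^n$ takes $\Omega(\sqrt n/\epsilon^2)$ samples \cite{CDKS}, and
subcube conditioning does not help on such distributions \cite{BC}.

Our tester first draws unconditional samples and then makes all its other
queries at once. A single batch would require $\Omega(\log|\Sigma|)$ queries, even
for $n=1$ \cite{ACK}.

\subsubsection*{Comparison to Previous Results}

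Table~\ref{tab} lists the earlier bounds. To our knowledge, that of \cite{BC} was
the best one that holds for all $q$ and is independent of the alphabet. The
closest later result is due to Adar, Fischer and Levi~\cite{AFL}, whose tester
also handles two unknown distributions. They encode letters in binary, so their
bound grows with $|\Sigma|$.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Known distribution & Alphabet & Samples & Reference\\
\hline\hline
arbitrary & arbitrary & $\OhT(n^2/\epsilon^2)$ & \cite{BC}\\
uniform & binary & $\OhT(\sqrt n/\epsilon^2)$ & \cite{CCKLW}\\
conditional marginals $\Omega(1)$ & bounded & $\OhT(n/\epsilon^2)$ & \cite{BCSV}\\
uniform & arbitrary & $\OhT(|\Sigma|^{21}\sqrt n/\epsilon^2)$ & \cite{CM}\\
arbitrary & arbitrary & $\OhT(n\log|\Sigma|/\epsilon^2)$ & \cite{AFL}\\
\hline
arbitrary & arbitrary & $\OhT(\sqrt n/\epsilon^2)$ & This paper\\
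\hline
uniform & binary & $\Omega(\sqrt n/\epsilon^2)$ & \cite{CDKS}\\
\hline
\end{tabular}
\caption{Identity testing with subcube conditioning, in total variation distance.}
\label{tab}
\end{table}

The testers of \cite{BCSV,CM} use a weaker oracle, in which each $A_i$ is a
singleton or all of $\Sigma$. With that oracle
$\Omega(\sqrt{n|\Sigma|}/\epsilon^2)$ samples are necessary (see \cite{CM}), so
our theorem needs the more general sets allowed in \cite{BC}.

\subsubsection*{Overview of Our Technique}

We draw $x\sim p$, shrink a subcube around $x$, and compare the marginals of $p$
and $q$ inside it at a random time. This outline follows \cite{CCKLW}, and the
shrinking process is a localization scheme in the sense of \cite{CE}. There are
three difficulties.

First, fixing one coordinate can reveal an unbounded amount of information. We
instead reveal random hash bits of a coordinate until one of its letters has
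constant conditional probability. For $n=1$ this resembles the comparison of an
element with a set of lighter ones in \cite{CRS,FJOPS}. A coordinate is hashed at
a speed roughly inverse to the probability of its heaviest letter. This
synchronizes the coordinates, and the process ends in polylogarithmic time for
every $\Sigma$.

Second, we cannot test letters that are very unlikely under $q$, although they
may be likely under $p$. We therefore fix an event and follow its conditional
probability under $q$ while the answers come from $p$. If $p$ and $q$ disagree on
the event, this probability must drift. Very unlikely letters contribute almost
nothing to the drift.

Third, the cost of comparing marginals depends on their covariances under the
unknown $p$. As in the pinning lemma \cite{Mon,RT}, large covariances force the
marginals of $p$ to move. Either the marginals of $q$ follow, which the tester can
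foresee, or a discrepancy persists, which it can detect. We make this precise by
sampling times in proportion to the upcoming movement of the marginals of $q$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:process} constructs the
restriction, and Section~\ref{sec:chain} proves the chain rule.
Section~\ref{sec:test} contains the tester and its analysis.

\section{Notations and Preliminaries}\label{sec:prelim}

The known distribution is $q$ and the unknown one is $p$. For $z\in\Sigma$, we
write $[i,z]$ for the event $\{x:x_i=z\}$. The covariance of two events is that of
their indicators, and $\|\cdot\|_F$ is the Frobenius norm. Powers of two may have
negative exponents, and $0/0=0$.

\medskip\noindent\textsc{Distances.} Put $h(u,u')=(\sqrt u-\sqrt{u'})^2$. The total
variation distance $d$ and the Hellinger distance $H$ are given by
\[
d(p,q)=\frac12\sum_x|p(x)-q(x)|,\qquad H(p,q)^2=\frac12\sum_x h(p(x),q(x)).
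\]
Both are metrics, and $H^2\le d\le\sqrt2H$. So it suffices to test in Hellinger
distance.

\medskip\noindent\textsc{The Subcube Condition Model.} A \emph{subcube} is a set
$B=A_1\times\dots\times A_n$ with $A_i\subseteq\Sigma$. On query $B$, the oracle
returns a fresh sample from $p(\cdot\mid B)$. We only query subcubes with
$p(B)>0$. We count queries and place no limit on computation with $q$.

\medskip\noindent\textsc{Parameters.} Let $\xi$ be the largest power of two not
exceeding $(\epsilon/(C_0n))^{20}$, and let $L=\log_2(1/\xi)$. The letters $c,C$
denote positive absolute constants that may change from line to line, and
$\poly(L)$ stands for $CL^C$. None of them depends on the absolute constant $C_0$,
which is chosen last and large. In particular, $L$ is as large as we need.

\medskip
We use one known tester.

\begin{lemma}[{\cite[Theorem 1]{DKW}}]\label{lem:dkw}
For every distribution $q'$ on $k$ points and every $m\ge1$, there is a test that
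uses at most $m$ independent samples from a distribution $p'$ on these points and
has the following guarantee. With probability at least $2/3$, it accepts if
$p'=q'$ and rejects if $H(p',q')^2\ge C\sqrt k/m$.
\end{lemma}

\section{A Random Restriction for Arbitrary Alphabets}\label{sec:process}

\subsection{Questions and histories}

The restriction is built by asking questions about a hidden point $x$ with
$q(x)>0$. A \emph{question} is an event $A=\{x:x_i\in U\}$. Time advances in ticks
$t=0,\theta,2\theta,\dots,T$, where $\theta\le\xi^2/(n|\Sigma|^2)$ is a power of
two. We write $\int_\sigma^\tau f=\theta\sum_{\sigma\le t<\tau}f_t$ and
$\int f=\int_0^Tf$. There are two kinds of tick.
\begin{itemize}
\item At an \emph{ordinary} tick at most one question is asked. Question $A$ is
chosen with probability $\theta\rho_t(A)$, and $\rho_t(A)$ is its \emph{rate}.
\item At a \emph{probe}, a list of at most $n$ questions is asked in order until
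the first ``yes''. The \emph{outcome} is the position of that answer, or
``none''. Here we set $\rho_t=0$.
\end{itemize}
Rates and lists depend only on $q$ and on the history $\F_t$, which consists of
the coins, questions and answers so far. The points consistent with the answers
form a subcube $B_t$.

Let $r$ be a distribution with support inside that of $q$, and put
$r_t=r(\cdot\mid B_t)$. If $x\sim r$, then the law of $x$ given $\F_t$ is $r_t$.
Thus $r_t(v)$ is a martingale for every event $v$. Define
\[
J^r_v(t)=\sum_A\rho_t(A)\,\Cov_{r_t}(v,A)^2 .
\]
The next lemma is a form of the entropy argument behind the pinning lemma.

\begin{lemma}\label{lem:move}
Let $x\sim r$ and $u_t=r_t(v)$. Let $\sigma=t_0\le\dots\le t_k=\tau$ be stopping
times, and let $u^*\in[\xi/4,1]$ be determined by $\F_\sigma$. Conditionally on
$\F_\sigma$, both
\[
h(u_\sigma,u^*)+\E\sum_j h(u_{t_j},u_{t_{j-1}})
\qquad\text{and}\qquad
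h(u_\sigma,u^*)+\E\int_\sigma^\tau\frac{J_v^r}{u}
\]
are at most $CL\,\E\,h(u_\tau,u^*)$.
\end{lemma}

\begin{proof}
Let $\mathrm{kl}(u,u')=u\ln(u/u')-u+u'$. For $u\in[0,1]$ and $u'\in(0,1]$,
\[
h(u,u')\le\mathrm{kl}(u,u')\le9\ln(e/u')\,h(u,u').
\]
The first inequality follows from $\ln y\le y-1$ with $y=\sqrt{u'/u}$. For the
second, use $\mathrm{kl}\le(u-u')^2/u'$ if $u\le4u'$, and
$\mathrm{kl}\le u\ln(1/u')$ otherwise. The martingale property gives
\[
\E\,\mathrm{kl}(u_\tau,u^*)=\mathrm{kl}(u_\sigma,u^*)+\E\sum_j\mathrm{kl}(u_{t_j},u_{t_{j-1}}),
\]
which proves the first bound.

Now let the $t_j$ run through all ticks. Suppose that an answer to $A$ has
probability $P$ and changes $u$ to $u'$. Then $P|u'-u|=|\Cov_{r_t}(v,A)|$ and
$Pu'\le u$, so
\[
P\,h(u',u)\ge\frac{P(u'-u)^2}{2(u'+u)}\ge\frac{\Cov_{r_t}(v,A)^2}{4u}.
\]
Summing over questions and ticks proves the second bound.
\end{proof}

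\subsection{The process}

The process keeps track of \emph{episodes}. An episode is a time interval
$[\sigma,\tau)$ attached to an event $v$ and to a power of two $\gamma$, its
\emph{scale}. While it is in progress, we will have $\gamma/4\le q_t(v)\le4\gamma$.

For $\sigma\le t\le\tau$, the \emph{variation} $V(t)$ of the episode is the maximum
of $\sum_jh(q_{t_j}(v),q_{t_{j-1}}(v))$ over all sequences
$\sigma\le t_0<t_1<\dots\le t$, where terms smaller than $\xi^2$ are omitted. The
\emph{cost} of the episode at time $t$ is
\[
\gamma+V(t)+\int_\sigma^tJ^q_v/\gamma .
\]
The cost stays constant after $\tau$.

The process has $L^2$ epochs. Each epoch is a hashing stage followed by a pinning
stage.

\medskip\noindent\textsc{Hashing stage.} The stage lasts $L^2$ time units, and all
coordinates start out \emph{live}. At each tick $t$, do the following for each
live coordinate $i$.
\begin{enumerate}
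\item If some letter $z_i$ has $q_t[i,z_i]>1/4$, make it the \emph{candidate} of
$i$. The coordinate is no longer live, and the other steps are skipped.
\item End an episode of $[i,z]$ at scale $\gamma$ if
$q_t[i,z]\notin[\gamma/2,4\gamma]$, or if the previous tick asked about
coordinate $i$. Then, for all $z$ and $\gamma$ with $q_t[i,z]\in[\gamma,2\gamma)$,
start an episode of $[i,z]$ at scale $\gamma$ unless one is in progress.
\item Consider the episodes of coordinate $i$ in this stage at scales
$\gamma\ge\xi$. If their total cost exceeds $L^4$, or some letter has had more
than $L^2$ of them at one scale, then $i$ is no longer live.
\item If $i$ is still live, let $M_i$ be the largest value of $\max_zq_{t'}[i,z]$
over the ticks $t'\le t$ of this stage that come after the last question about
$i$, if there was one. Put
\[
a_i=\max(1/M_i,\ \xi/M_i^2).
\]
For each $U\subseteq\Sigma$, give the question $A=\{x:x_i\in U\}$ the rate
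\[
\rho_t(A)=a_i\,2^{-|\Sigma|}\cdot4q_t(A)(1-q_t(A)).
\]
\end{enumerate}
When a coordinate stops being live, or the stage ends, its episodes end.

\medskip\noindent\textsc{Pinning stage.} The \emph{minority event} of a coordinate
with a candidate is whichever of $[i,z_i]$ and its complement is currently less
likely under $q_t$, with ties broken arbitrarily. The stage has $L^3$ rounds,
followed by a probe that lists all minority events. A round lasts $\theta+1$ time
units and proceeds as follows.
\begin{enumerate}
\item Choose a uniformly random power of two $\gamma\in[1/(100n),1/2]$. Let
$\mathcal I$ be the set of minority events whose probability lies in
$(\gamma/2,\gamma]$.
\item Make a probe that lists each member of $\mathcal I$ independently with
probability $1/(100n\gamma)$.
\item If the outcome is ``none'', each $v\in\mathcal I$ with
$q_t(v)\in[\gamma/4,3\gamma/2]$ starts an episode at scale $\gamma$. During the
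episode, $v$ is asked at rate $1$. The episode ends when $q_t(v)$ leaves that
interval, its cost exceeds $\gamma L^3$, or the round ends.
\end{enumerate}

The total rate is always at most $n|\Sigma|^2\le1/\theta$, so the process is well
defined. Probes occur at fixed ticks. Their number and the time $T$ are at most
$\poly(L)$.

\subsection{Termination}

Call $[i,z]$ \emph{light} at time $t$ if $i$ is live and $q_t[i,z]<\xi$. The
following quantity measures what the tester will ignore:
\[
Y=\one[q_T(x)<1]+\int\sum_{[i,z]\text{ light}}a_i\,q_t[i,z]\,\bigl(\one[x_i=z]+q_t[i,z]\bigr).
\]

\begin{lemma}\label{lem:term}
If $x\sim q$, then $\E Y\le CL^2n\xi$.
\end{lemma}

We first prove three claims, all for $x\sim q$. Observe that a random variable
$R\ge0$ with mean $1$ satisfies
\begin{equation}\label{eq:sqrt}
\E\sqrt R=1-\tfrac12\E(\sqrt R-1)^2\le1-\tfrac1{40}\Pr\bigl[|R-1|\ge\tfrac12\bigr].
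\end{equation}

\begin{claim}\label{cl:hash}
A live coordinate $i$ is asked about at a total rate in $[3a_i/4,a_i]$. Answers
about $i$ that exclude a given letter occur at rate at least $a_i/6$. If
$g\in\mathbb R^\Sigma$ has sum zero, then
\begin{equation}\label{eq:hash}
\sum_U\rho_t(\{x_i\in U\})\Bigl(\sum_{z\in U}g_z\Bigr)^2\ge\frac{a_i}{16}\|g\|_2^2 .
\end{equation}
\end{claim}

\begin{proof}
Let $\nu=(q_t[i,z])_z$, so that $\|\nu\|_2^2\le1/4$. Encode a uniform set $U$ by
signs $\chi\in\{\pm1\}^\Sigma$, and put $y=\langle\chi,\nu\rangle$. Then
$4q_t(A)(1-q_t(A))=1-y^2$, and the total rate is $a_i(1-\|\nu\|_2^2)$.

Letter $z$ is excluded at rate $a_i\E[(1-y^2)(1-\chi_zy)]/2$. This is at least
$a_i/6$ because $|y(1-y^2)|\le0.39$.

The left side of \eqref{eq:hash} equals $a_i\E[(1-y^2)\langle\chi,g\rangle^2]/4$.
Expanding the fourth moment gives
$\E[y^2\langle\chi,g\rangle^2]\le3\|\nu\|_2^2\|g\|_2^2$, and \eqref{eq:hash} follows.
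\end{proof}

\begin{claim}\label{cl:count}
There is an absolute constant $\varrho<1$ with the following property. Fix a
hashing stage, the history before it, a coordinate and a scale $\gamma$. The
expected number of letters with more than $k$ episodes at scale $\gamma$ is at
most $2\varrho^k/\gamma$. Hence the expected number of episodes at scale $\gamma$ is
at most $C/\gamma$.
\end{claim}

\begin{proof}
Fix a letter $z$ and write $u_t=q_t[i,z]$. Condition on the history at the start
of an episode $[\sigma,\tau)$, and put $R=u_\tau/u_\sigma$. A further episode is
possible only if this one ends in Step~2. Call that event $\mathcal G$.

Leaving $[\gamma/2,4\gamma]$ forces $|R-1|\ge1/2$. By Claim~\ref{cl:hash}, a question
about $i$ gives $R=0$ with probability at least $1/6$. Therefore
$\Pr[|R-1|\ge1/2]\ge\Pr[\mathcal G]/7$. By \eqref{eq:sqrt} and Cauchy--Schwarz,
\[
\E[\sqrt R\,\one_{\mathcal G}]\le
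\min\bigl(1-\Pr[\mathcal G]/280,\ \sqrt{\Pr[\mathcal G]}\bigr)\le\varrho<1 .
\]
Between episodes $\sqrt{u_t}$ is a supermartingale, and each episode starts with
$u_t\in[\gamma,2\gamma)$. Thus, given that a first episode starts, there are more
than $k$ episodes with probability at most $\sqrt2\varrho^k$.

By the maximal inequality, a first episode starts with probability at most
$u/\gamma$, where $u$ is the probability of $z$ at the start of the stage. Summing
over $z$ proves the claim.
\end{proof}

\begin{claim}\label{cl:cost}
Given the history at its start, an episode at scale $\gamma\ge\xi$ has expected
final cost at most $C\gamma L^2$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:move} with $u_t=q_t(v)$ and $u^*=u_\sigma$. Since
$\E h(u_\tau,u_\sigma)\le2u_\sigma\le8\gamma$, the integral in the cost has
expectation at most $CL\gamma$.

To bound $V$, fix a power of two $\kappa\in[\xi,1]$. Starting from $\sigma$, mark a
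tick whenever $\sqrt{u_t}$ has moved by at least $\kappa/2$ since the previous
mark. By Lemma~\ref{lem:move}, the expected number of marks is at most
$CL\gamma/\kappa^2$. If $h(u_{t'},u_t)\ge\kappa^2$ with $t<t'$, then $(t,t']$
contains a mark. So the terms of $V(\tau)$ that lie in $[\kappa^2,4\kappa^2)$ have
expected sum at most $CL\gamma$. There are $L+1$ values of $\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:term}]
Fix an epoch, the history before it, and a coordinate $i$.

\emph{Hashing.} By Claim~\ref{cl:hash}, the expected time for which $i$ is live is
at most $\frac43\E\sum1/a_i$, where the sum is over the questions about $i$. If a
question is asked while $M_i\in[\gamma,2\gamma)$, then an episode at scale $\gamma$
has started since the previous question about $i$, or since the start of the
stage. By Claim~\ref{cl:count}, the expected live time is therefore at most
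\[
\sum_\gamma\frac C\gamma\min\Bigl(2\gamma,\frac{4\gamma^2}{\xi}\Bigr)\le CL .
\]
By Claims~\ref{cl:count} and~\ref{cl:cost}, the total cost in Step~3 has
expectation at most $CL^3$. The other limit in Step~3 is exceeded with
probability at most $4\varrho^{L^2}/\xi$. By Markov's inequality, $i$ receives a
candidate with probability at least $1/2$. So with probability at least $1/8$ it
receives a candidate equal to $x_i$.

\emph{Pinning.} Let $e_t$ be the probability of the minority event of a coordinate
with a candidate. Both $e_t$ and $\sqrt{e_t}$ are supermartingales, by concavity.
Suppose $e_t>1/(100n)$ just before a round. With probability at least $1/L$, the
chosen scale puts the minority event $v$ in $\mathcal I$.

In that case, let $R$ be the factor by which $q_t(v)$ has changed at the end of
its episode, or just after the probe if no episode starts. Asking $v$ moves its
probability to $0$ or $1$. Hence $|R-1|\ge1/2$ unless the probe receives a
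``yes'', the cost limit is exceeded, or $v$ goes unasked for a full time unit of
its episode. These events have probabilities at most $1/100$, $C/L$ and
$\exp(-1)$, respectively.

By \eqref{eq:sqrt}, such a round multiplies $\sqrt{e_t}$ by at most $1-c/L$ in
expectation. Stop this estimate at the first round that begins with
$e_t\le1/(100n)$, and use that $e_t$ is a supermartingale from then on. At the
final probe we get
\[
\E e_t\le\frac1{100n}+(1-c/L)^{L^3}\le\frac1{50n}.
\]
So that probe has outcome ``none'' with probability at least $49/50$. In this
case it determines for every candidate whether it is correct.

Thus each epoch determines $x_i$ with probability at least $1/8-1/50\ge1/10$, and
$\Pr[q_T(x)<1]\le n(0.9)^{L^2}\le\xi$.

\emph{Light letters.} A question about $i$ ends every episode of that coordinate.
By Claims~\ref{cl:hash} and~\ref{cl:count}, in one stage the expected integral of
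$a_i\cdot\#\{z:q_t[i,z]\in[\gamma,2\gamma)\}$ over the live ticks is at most
$C/\gamma$. Hence one coordinate in one stage contributes at most
$\sum_{\gamma<\xi}8\gamma^2\cdot C/\gamma\le C\xi$ to the expected integral in $Y$.
\end{proof}

Define the \emph{exceptional set}
\[
\Bad=\{x: q(x)=0\ \text{ or }\ \E[Y\mid x]>\sqrt\xi\}.
\]
It does not depend on $p$. By Lemma~\ref{lem:term} and Markov's inequality,
\begin{equation}\label{eq:bad}
q(\Bad)\le CL^2n\sqrt\xi .
\end{equation}

\section{Chain Rule of Conditional Distances}\label{sec:chain}

Throughout this section we assume $p(\Bad)=0$ and take $x\sim p$. In particular,
$\E Y\le\sqrt\xi$. When the tick is clear, we write $\mu_v=p_t(v)$ and
$\nu_v=q_t(v)$.

\subsection{Classes and weights}

We group the events into $O(L^2)$ \emph{classes}. A class has a set $S_t$ of
members at each tick, a scale $\gamma$, and two parameters $\beta$ and $N$.
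\begin{itemize}
\item There is a \emph{hashing class} for each pair of powers of two
$\xi\le\gamma\le b\le1/4$. Its members are the events $[i,z]$ that have a hashing
episode at scale $\gamma$ in progress and satisfy $M_i\in[b,2b)$. Put
$\beta=\sqrt{\gamma/b}$ and $N=n$.
\item There is a \emph{pinning class} for each scale $\gamma$ of the pinning stage.
Its members are the events with a pinning episode at scale $\gamma$ in progress.
Put $\beta=\sqrt\gamma$ and $N=n\gamma$.
\end{itemize}
In both cases $\beta\le1$ and $1/100\le N\le n$. For $r\in\{p,q\}$ and every event
$v$,
\begin{equation}\label{eq:rate}
J^r_v(t)\ge\frac{\beta^2}{32\gamma}\sum_{v'\in S_t}\Cov_{r_t}(v,v')^2 .
\end{equation}
For a hashing class this follows from \eqref{eq:hash}, since $a_i=1/M_i>1/(2b)$.
For a pinning class it holds because every member is asked at rate $1$.

During an episode $M_i$ cannot decrease. So the part of an episode that is spent
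in a given class is an interval, which we call a \emph{visit} if it is nonempty.

Fix a class and define
\[
D_t=\sum_{v\in S_t}h(\mu_v,\nu_v),\qquad
X_t=\sum_{v\in S_t}\frac{J^p_v}{\mu_v},\qquad
G_t=\sum_{v\in S_t}\frac{J^q_v}{\gamma}.
\]
The \emph{conditional distance} $D_t$ is at most $2n$. The quantities $X_t$ and
$G_t$ will bound the noise in a test for it.

The \emph{clock} $w(t)$ of the class is the sum of two nondecreasing parts.
\begin{itemize}
\item Each episode of the same kind and scale as the class contributes its
variation at the last tick, up to $t$, at which it is in progress.
\item Each visit of an event $v$ that has ended by time $t$ contributes
$\one[x\in v]+\gamma$.
\end{itemize}
From time $T$ on, let $S_t$ be empty and $w$ constant. The \emph{weight} of a tick
and its conditional mean are
\[
W_t=N+G_t+\sum_\ell\frac{w(t+\ell)-w(t)}{\ell},\qquad \Wb_t=\E[W_t\mid\F_t],
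\]
where $\ell$ ranges over the powers of two in $[\xi^2,1/\xi]$. Note that
$\Wb_t\ge N+G_t$. The weight $W_t$ depends only on $q$, $x$ and the full history,
so the tester can compute it.

\begin{lemma}\label{lem:budget}
There is $K=\poly(L)$ such that, for every class and every $x$ with $q(x)>0$, we
always have $\int W\le Kn$, and $\E[\int W\mid x]\le KN$.
\end{lemma}

\begin{proof}
We have $\int W\le NT+\int G+CL\,w(T)$. The last tick of an episode adds at most
$16\gamma$ to $\int J_v^q/\gamma$, because $\theta J^q_v\le\nu_v^2$. So, apart from
the terms $\one[x\in v]$, the cost limits bound $\int G+w(T)$ by $CnL^4$ per
hashing stage, or by $Cn\gamma L^3$ per round.

In a hashing stage the terms $\one[x\in v]$ add at most $nL^2$, by Step~3. In a
round, suppose that $x$ lies in $k\le n$ events of $\mathcal I$. These terms add
at most $k$, and they add nothing unless the probe has outcome ``none''. Their
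expected sum is at most $k(1-1/(100n\gamma))^k\le100n\gamma$.
\end{proof}

\subsection{The chain rule}

The \emph{detection rate} of a class is
\[
\pi=\frac1N\,\E\int\Wb\,\min\Bigl(1,\frac{\beta D}{\sqrt{X+\Wb}}\Bigr).
\]
If the $j$th probe occurs at tick $t$, let $H_j$ be the Hellinger distance between
the laws of its outcome under $p_t$ and under $q_t$, given its list.

\begin{lemma}[Chain Rule]\label{lem:chain}
\[
H(p,q)^2\le\poly(L)\Bigl(\sqrt n\sum_{\text{classes}}\pi+\sum_j\E H_j^2+n^2\sqrt\xi\Bigr).
\]
\end{lemma}

For each class put $s=\beta\sqrt{n/N}$. Thus $s=\beta$ for hashing classes and
$s=1$ for pinning classes. Call a tick \emph{loud} for a class if
$\beta D_t>\Wb_t^{1/2}$. Let $\zeta$ be the first tick that is loud for some class,
or $T$ if there is none. Put $\Lambda_t=\sum_{\text{classes}}sD_t$. The chain rule
follows by combining the next two lemmas.

\begin{lemma}\label{lem:drift}
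We have $H(p,q)^2\le\poly(L)\,\Psi$, where
\[
\Psi=\sqrt\xi+\Pr[\zeta<T]+\E\int_0^\zeta\Lambda+\sum_j\E H_j^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:class}
For every class,
\[
\Pr[\text{some tick is loud}]+\E\int sD\,\one[\text{not loud}]
\le\poly(L)\sqrt n\,\bigl(\pi+n\sqrt\xi\bigr).
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:drift}}

Fix $E\subseteq\Sigma^n$ and put $y_t=q_t(E)$. Define
\[
\mathcal A=\E\sum_{t<\zeta}\bigl|\E[y_{t+\theta}-y_t\mid\F_t]\bigr|,\qquad
\mathcal V=\E\sum_{t<\zeta}(y_{t+\theta}-y_t)^2 .
\]
Telescoping $y_t$ and $y_t^2$, and using $0\le y_t\le1$, gives
\begin{equation}\label{eq:tele}
|\E y_{\min(t,\zeta)}-y_0|\le\mathcal A,\qquad
\mathcal V\le\E y_\zeta^2+2\mathcal A\le y_0+3\mathcal A .
\end{equation}
We bound $\mathcal A$ tick by tick, using
\begin{equation}\label{eq:split}
|u-u'|\le h(u,u')+2\sqrt{u'\,h(u,u')}.
\end{equation}

\emph{Ordinary ticks.} Write $g_A=\Cov_{q_t}(E,A)$, so that $|g_A|\le\nu_A$. When
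$A$ is asked, the change of $y$ has mean and second moment
\[
\frac{g_A(\mu_A-\nu_A)}{\nu_A(1-\nu_A)}
\qquad\text{and}\qquad
g_A^2\Bigl(\frac{\mu_A}{\nu_A^2}+\frac{1-\mu_A}{(1-\nu_A)^2}\Bigr)\ge g_A^2 .
\]
Hence
\begin{equation}\label{eq:drift}
\E[y_{t+\theta}-y_t\mid\F_t]=\theta\sum_va_vg_v(\mu_v-\nu_v).
\end{equation}
In a pinning stage, $v$ ranges over the events being asked, and
$a_v=1/(\nu_v(1-\nu_v))$. In a hashing stage, $v$ ranges over all $[i,z]$ with $i$
live, and $a_v=a_i$. Here we used that, for two vectors $g,g'$ of sum zero, the
average of $4(\sum_{z\in U}g_z)(\sum_{z\in U}g'_z)$ over $U$ is
$\langle g,g'\rangle$.

A light event contributes at most $a_v\nu_v(\mu_v+\nu_v)$ to the sum in
\eqref{eq:drift}, in absolute value. So light events contribute at most
$\E Y\le\sqrt\xi$ to $\mathcal A$.

Every other $v$ belongs to a class with $a_v\nu_v\le4s$. In a pinning stage this
holds because $\nu_v\le3/4$. In a hashing stage, take the scale $\gamma$ with
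$\nu_v\in[\gamma,2\gamma)$, and note that $a_v\nu_v\le2\gamma/b\le2\beta$.

Let $\theta\Gamma_t=\E[(y_{t+\theta}-y_t)^2\mid\F_t]$. Then
\[
\sum_va_vg_v^2\le16(\Gamma_t+\Lambda_t).
\]
In a hashing stage this follows from \eqref{eq:hash}. In a pinning stage, an event
with $\mu_v\ge\nu_v/4$ adds at least $g_v^2/(4\nu_v)\ge a_vg_v^2/16$ to $\Gamma_t$.
An event with $\mu_v<\nu_v/4$ has $a_vg_v^2\le4\nu_v\le16h(\mu_v,\nu_v)$.

By \eqref{eq:split} and Cauchy--Schwarz, the events that are not light therefore
satisfy
\[
\sum_va_v|g_v|\,|\mu_v-\nu_v|
\le4\Lambda_t+2\sqrt{4\Lambda_t\textstyle\sum_va_vg_v^2}
\le C\bigl(\Lambda_t+\sqrt{\Gamma_t\Lambda_t}\bigr).
\]
By Cauchy--Schwarz again, they contribute at most $C(\Psi+\sqrt{\Psi\mathcal V})$
to $\mathcal A$.

\emph{Probes.} Suppose that outcome $o$ of the $j$th probe has probability $P_o$
under $p_t$ and $Q_o$ under $q_t$, and that it leads to the value $y^o$. Then
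$\sum_oQ_oy^o=y_t$. By \eqref{eq:split}, the mean change of $y$ satisfies
\[
\Bigl|\sum_o(P_o-Q_o)y^o\Bigr|\le2H_j^2+2\sqrt{2H_j^2\,y_t}.
\]

\emph{Conclusion.} There are $\poly(L)$ probes. Adding the contributions and using
\eqref{eq:tele}, we obtain $\mathcal A\le\eta+\sqrt{\eta(y_0+\mathcal A)}$ with
$\eta=\poly(L)\Psi\ge\Psi$. Thus $\mathcal A\le C(\eta+\sqrt{\eta y_0})$.

If $\zeta=T$ and $q_T(x)=1$, then $y_\zeta=\one[x\in E]$. Hence
$|\E y_\zeta-p(E)|\le\Psi$, and
\begin{equation}\label{eq:events}
|p(E)-q(E)|\le C\bigl(\eta+\sqrt{\eta\,q(E)}\bigr)\qquad\text{for every }E .
\end{equation}

We pass from events to Hellinger distance by bucketing, as in reverse data
processing inequalities \cite{PJL}. For $0\le k<L$ and each choice of sign, let $E$
consist of the points where $\pm(p-q)/(p+q)\in(2^{-k-1},2^{-k}]$. Then
$q(E)\le2^{k+1}|p(E)-q(E)|$, so \eqref{eq:events} gives $|p(E)-q(E)|\le C2^k\eta$.
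Thus $E$ contributes at most $C\eta$ to the sum $\sum_x(p(x)-q(x))^2/(p(x)+q(x))$.
The points outside these $2L$ sets contribute at most $2\xi^2$. This sum is at
least $2H(p,q)^2$, which proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:class}}

Fix a class and put
\[
\phi_t=\min\bigl(1,\beta D_t/\Wb_t^{1/2}\bigr),\qquad I=\E\int\Wb\phi .
\]
Thus $I/N$ is what the detection rate would be without the unknown noise $X$. We
show that $X$ costs only a factor $\poly(L)$. The first claim says that a
discrepancy between $p$ and $q$ can disappear only if the clock advances.

\begin{claim}\label{cl:persist}
There is $K_1=CL\ge1$ such that, for bounded stopping times $\sigma<\tau$ and on the
event $D_\sigma\ge\sqrt\xi$,
\[
D_\sigma+\E\Bigl[\int_\sigma^\tau X\Bigm|\F_\sigma\Bigr]
\le K_1\,\E\bigl[D_\tau+w(\tau)-w(\sigma)\bigm|\F_\sigma\bigr].
\]
\end{claim}

\begin{proof}
Condition on $\F_\sigma$. Suppose that a visit of $v$ meets $[\sigma,\tau)$ in a
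nonempty interval $[\sigma',\tau')$. This is known at time $\sigma'$. Apply
Lemma~\ref{lem:move} on this interval with $r=p$ and $u^*=q_{\sigma'}(v)$, and sum
over the visits. We get
\[
D_\sigma+\E\int_\sigma^\tau X\le CL\;\E\sum_{\text{visits}}h\bigl(p_{\tau'}(v),q_{\sigma'}(v)\bigr).
\]

If the visit ends at $\tau'$, its term is at most $p_{\tau'}(v)+4\gamma$. At that
time the clock gains $\one[x\in v]+\gamma$, whose mean given $\F_{\tau'}$ is
$p_{\tau'}(v)+\gamma$.

Otherwise $\tau'=\tau$ and $v\in S_\tau$. Since $\sqrt h$ is a metric, the term is
at most
\[
2h(p_\tau(v),q_\tau(v))+2h(q_\tau(v),q_{\sigma'}(v))
\le2h(p_\tau(v),q_\tau(v))+2\bigl(V(\tau)-V(\sigma')\bigr)+2\xi^2 .
\]

We have $|S_\tau|\le2n/\xi$. So the claimed inequality holds with an additive error
$CLn\xi$. This error is at most $D_\sigma/2$, and doubling $K_1$ absorbs it.
\end{proof}

\begin{claim}\label{cl:exc}
Let $a\in[\sqrt\xi,2n]$ and $\omega\in[N,1/\xi]$. Let $\mathcal R$ be the set of
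ticks with $D_t\ge a$ and $\Wb_t\le\omega$. Then
\[
\min\Bigl(1,\frac{\beta a}{\sqrt\omega}\Bigr)
\Bigl(a\Pr[\mathcal R\ne\emptyset]+\E\int X\one_{\mathcal R}\Bigr)\le CL^2I .
\]
\end{claim}

\begin{proof}
Put $a'=a/(4K_1)$, and let $\ell$ be the power of two in $(a'/(2\omega),a'/\omega]$.
It lies in $[\xi^2,1/\xi]$, so
\begin{equation}\label{eq:ahead}
\E[w(t+\ell)-w(t)\mid\F_t]\le\ell\,\Wb_t .
\end{equation}
Define $F_t=\min(D_t,\ell\Wb_t)\,\one[D_t>a']$, and fix a grid of ticks with spacing
$\ell$.

Let $\sigma$ be the first tick in $\mathcal R$, if there is one. Let $\tau$ be the
first grid tick after $\sigma$ with $D_\tau\le\max(a',\ell\Wb_\tau)$. It exists
because $D$ vanishes from time $T$ on. Then $D_\tau\le a'+F_\tau$, and every grid
tick $t\in(\sigma,\tau)$ has $\ell\Wb_t=F_t$. Also $\ell\Wb_\sigma\le a'$.

Apply \eqref{eq:ahead} at $\sigma$ and at the grid ticks in $(\sigma,\tau)$. Then
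Claim~\ref{cl:persist} gives, conditionally on $\F_\sigma$,
\[
a+\E\int_\sigma^\tau X\le\frac a2+K_1\,\E\sum_{\text{grid }t\in(\sigma,\tau]}F_t .
\]
Repeat the construction from the first tick of $\mathcal R$ at or after $\tau$, and
so on. The intervals $[\sigma,\tau)$ cover $\mathcal R$, and the intervals
$(\sigma,\tau]$ are disjoint. Summing over them and averaging over the
$\ell/\theta$ shifts of the grid, we obtain
\begin{equation}\label{eq:flux}
\frac a2\Pr[\mathcal R\ne\emptyset]+\E\int X\one_{\mathcal R}\le K_1\,\E\int F/\ell .
\end{equation}

Clearly $F/\ell\le\Wb$. Since $F$ vanishes unless $D>a'$, we also have
\[
\frac F\ell\le\sqrt{\frac{D\Wb}{\ell}}\;\one[D>a']
\le D\sqrt{\frac{\Wb}{a'\ell}}\le\frac{6K_1\sqrt\omega}{a}\,D\sqrt{\Wb}.
\]
Together these give $\min(1,\beta a/\sqrt\omega)\,F/\ell\le6K_1\Wb\phi$. Now use
\eqref{eq:flux}.
\end{proof}

We can now prove the lemma. Call a tick \emph{regular} if $D_t\ge\sqrt\xi$ and
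$\Wb_t\le1/\xi$. At every other tick $\phi_t\le10n\sqrt\xi$, because
$\Wb_t\ge1/100$ and $D_t\le2n$. By Lemma~\ref{lem:budget}, those ticks contribute at
most $10n\sqrt\xi\,KN$ to $I$.

Divide the regular ticks into $O(L^2)$ groups of the form $a\le D_t<2a$,
$\omega/2<\Wb_t\le\omega$. Within a group $\phi_t\le3\min(1,\beta a/\sqrt\omega)$.
Claim~\ref{cl:exc} therefore gives
\[
\E\int X\phi\,\one[\text{regular}]\le K_2I\qquad\text{with }K_2=CL^4 .
\]
So the regular ticks with $X_t>2K_2\Wb_t$ contribute at most $I/2$ to $I$. The ticks
with $X_t\le2K_2\Wb_t$ contribute at most $\sqrt{2K_2+1}\,N\pi$. It follows that
\begin{equation}\label{eq:ideal}
I/N\le\poly(L)\bigl(\pi+n\sqrt\xi\bigr).
\end{equation}

At a tick that is not loud, $\Wb\phi=\beta D\sqrt{\Wb}\ge\beta\sqrt N\,D=sDN/\sqrt n$.
Hence
\[
\E\int sD\,\one[\text{not loud}]\le\sqrt n\,I/N .
\]

At a loud tick, let $a$ be the power of two with $a\le D_t<2a$. Then
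$N\le\Wb_t<4\beta^2a^2$. Apply Claim~\ref{cl:exc} with $\omega=4\beta^2a^2$, and sum
over the powers of two $a\in(\sqrt N/(2\beta),2n]$. This gives
\[
\Pr[\text{some tick is loud}]\le CL^2\beta I/\sqrt N\le CL^2\sqrt n\,I/N .
\]
The last two bounds and \eqref{eq:ideal} prove the lemma. \qed

\section{Testing Identity with a Known Distribution}\label{sec:test}

We need a test for the conditional distance $D_t$. We use the inner-product
statistic for mean testing \cite{CDKS,CCKLW}. The analysis must allow events that
are much likelier under the unknown distribution than under the known one.

\begin{lemma}\label{lem:mean}
Let $q'$ be a known distribution and $p'$ an unknown one. Let $S$ be a set of events
with $\nu_v=q'(v)\in[\gamma/4,4\gamma]$. Write $\mu_v=p'(v)$, and let
$\mathbf C^p,\mathbf C^q$ be the covariance matrices of these events under $p',q'$.
Put
\[
D=\sum_vh(\mu_v,\nu_v),\qquad
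\Xi=\sum_{v,v'}\frac{(\mathbf C^p_{vv'})^2}{\mu_v}+\frac{\|\mathbf C^q\|_F^2}{\gamma}.
\]
For every $m\ge1$ there is a test that uses $2m$ samples from $p'$ and has the
following guarantee. With probability at least $2/3$, it accepts if $p'=q'$, and it
rejects if $D>0$ and $m\ge C\sqrt{\Xi/\gamma}/D$.
\end{lemma}

\begin{proof}
Let $\hat\mu,\hat\mu'$ be the empirical frequencies in two batches of $m$ samples.
Reject if
\[
Z=\sum_v(\hat\mu_v-\nu_v)(\hat\mu'_v-\nu_v)>10\|\mathbf C^q\|_F/m .
\]
If $p'=q'$, then $Z$ has mean $0$ and variance $\|\mathbf C^q\|_F^2/m^2$, so the test
accepts with probability at least $0.99$.

For the other case, put $c_0=10^{-4}$. Let $\lambda$ be the least number of the form
$4^k\gamma$, with $k\ge2$, such that
\[
\sum_{v:\,\mu_v>\lambda}\mu_v\le c_0D\sqrt{\gamma/\lambda}.
\]
Let $U=\{v:\mu_v\le\lambda\}$ and $\Delta=\sum_{v\in U}(\mu_v-\nu_v)^2$. Outside $U$ we
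have $h(\mu_v,\nu_v)\le\mu_v$, so $U$ carries at least half of $D$. Since
$(\mu_v-\nu_v)^2\ge\nu_vh(\mu_v,\nu_v)$, we get $\Delta\ge\gamma D/8$.

If $\lambda>16\gamma$, then by minimality the events with
$\mu_v\in(\lambda/4,\lambda]$ satisfy $\sum\mu_v\ge c_0D\sqrt{\gamma/\lambda}$. Each of
them has $(\mu_v-\nu_v)^2\ge\mu_v\lambda/8$. So in all cases
\[
\Delta\ge c_0D\sqrt{\gamma\lambda}/8 .
\]

Let $\mathbf C$ be the restriction of $\mathbf C^p$ to $U\times U$. Both
$\|\mathbf C\|_F$ and $\|\mathbf C^q\|_F$ are at most $\sqrt{\lambda\Xi}$. This is at
most $10^{-4}m\Delta$ if the constant in the lemma is large. The part of $Z$ indexed
by $U$ has mean $\Delta$ and variance at most
$2\Delta\|\mathbf C\|_F/m+\|\mathbf C\|_F^2/m^2$. By Chebyshev's inequality, it exceeds
$3\Delta/4$ with probability at least $0.99$.

The rest of $Z$ is at least $-\sum_{v\notin U}\nu_v(\hat\mu_v+\hat\mu'_v)$. This sum has
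mean at most $2c_0\gamma D\le16c_0\Delta$, so it is below $\Delta/4$ with probability
at least $0.99$. When both events hold, $Z>\Delta/2$ and the test rejects.
\end{proof}

Let $Q=\lceil L^{c_1}\sqrt n/\epsilon^2\rceil$, where $c_1$ is a large absolute
constant. The tester divides its samples according to Levin's work investment
strategy (see \cite{Gol}), as does the tester of \cite{BC}.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1: The Alphabet-Free Identity Tester}

\smallskip
Output REJECT if the oracle ever returns a point of $\Bad$.

For each power of two $m$ with $1\le m\le Q$, repeat the following
$\lceil Q/m\rceil$ times.
\begin{enumerate}
\item For each class, run this trial.
\begin{enumerate}
\item Draw $x\sim p$.
\item Choose a full history and a tick $t<T$ with probability
$\Pr[\text{history}\mid x]\cdot\theta W_t/(KN)$. With the remaining probability,
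end the trial.
\item Run the test of Lemma~\ref{lem:mean} on $p_t$, $q_t$ and $S_t$ with parameter
$m$, independently $L^2$ times. Output REJECT if most runs reject.
\end{enumerate}
\item For each probe, run this trial.
\begin{enumerate}
\item Draw $x\sim p$, and run the process until the list of this probe is chosen, at
tick $t$.
\item Run the test of Lemma~\ref{lem:dkw} on the laws of the outcome under $p_t$ and
$q_t$ with parameter $m$, independently $L^2$ times. Output REJECT if most runs
reject.
\end{enumerate}
\end{enumerate}
Output ACCEPT.
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a finite set, $q$ a distribution over $\Sigma^n$, and $0<\epsilon<1$.
Algorithm~1 makes at most
\[
C\,\frac{\sqrt n}{\epsilon^2}\,\log^C\frac{2n}{\epsilon}
\]
subcube conditional queries, in two batches, where $C$ is an absolute constant. With
probability at least $2/3$, it accepts if $p=q$ and rejects if $H(p,q)\ge\epsilon$.
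When run with $\epsilon/\sqrt2$, it therefore rejects every $p$ with
$d(p,q)\ge\epsilon$ with probability at least $2/3$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:budget}, the probabilities in Step~1(b) sum to at most $1$. Once $x$
is known, simulating the process takes no queries. A sample from $p_t$ is one query on
the subcube $B_t$, and it determines a sample of the outcome of a probe at tick $t$.
All the points $x$ can be drawn in a first batch, and all other queries made in a
second.

\subsubsection{Sample Complexity of Algorithm 1}

A trial with parameter $m$ makes at most $1+2mL^2$ queries. There are $O(L)$ values of
$m$, and $\poly(L)$ classes and probes. The total is at most $\poly(L)\,Q$, as
claimed.

\subsubsection{Correctness of Algorithm 1}

\textsc{Completeness.} Let $p=q$. Each majority vote rejects with probability at most
$e^{-cL^2}$.

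By Doob's inequality, $\E\max_tq_t(\Bad)\le2\sqrt{q(\Bad)}$. By
Lemma~\ref{lem:budget}, Step~1(b) multiplies the probability of any history by at most
$n/N\le100n$. So each query returns a point of $\Bad$ with probability at most
$200n\sqrt{q(\Bad)}$.

By \eqref{eq:bad} and a union bound, the probability of rejection is at most
\[
\poly(L)\,Q\,\bigl(e^{-cL^2}+n^{3/2}\xi^{1/4}\bigr).
\]
This is below $1/3$ when $C_0$ is large.

\medskip\noindent\textsc{Soundness.} Let $H(p,q)\ge\epsilon$. The algorithm draws at
least $Q$ unconditional samples. If $p(\Bad)\ge\epsilon^2/4$, one of them lies in $\Bad$
with probability at least $2/3$.

Otherwise put $p'=p(\cdot\mid\Sigma^n\setminus\Bad)$. Then
$H(p,p')\le\sqrt{p(\Bad)}\le\epsilon/2$. In an accepting run, every sample lies outside
$\Bad$. Such a sample is at least as likely under $p'(\cdot\mid B)$ as under
$p(\cdot\mid B)$, for every subcube $B$. Hence the algorithm accepts $p'$ with at least
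the probability with which it accepts $p$. We may therefore assume that
\[
p(\Bad)=0\qquad\text{and}\qquad H(p,q)\ge\epsilon/2 .
\]

Now the chain rule applies. By the choice of $\xi$, its term $\poly(L)n^2\sqrt\xi$ is at
most $\epsilon^2/8$. So at least one of the following holds, where $\poly(L)$ does not
depend on $c_1$:
\begin{equation}\label{eq:cases}
\pi\ge\frac{\epsilon^2}{\poly(L)\sqrt n}\ \text{ for some class},\qquad\text{or}\qquad
\E H_j^2\ge\frac{\epsilon^2}{\poly(L)}\ \text{ for some probe}.
\end{equation}

For a trial of a class that selects the tick $t$, put
$\psi=\min\bigl(1,\beta D_t/(X_t+\Wb_t)^{1/2}\bigr)$. By \eqref{eq:rate}, the quantity
$\Xi$ in Lemma~\ref{lem:mean} satisfies
\[
\Xi/\gamma\le32(X_t+G_t)/\beta^2\le32(X_t+\Wb_t)/\beta^2 .
\]
Put $\psi=0$ if no tick is selected. The trial selects $t$ together with a given
history up to $t$ with probability $\theta\Wb_t/(KN)$ times the probability of that
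partial history. Hence $\E\psi=\pi/K$.

For a trial of the $j$th probe, put $\psi=H_j^2/\sqrt n$.

By Lemmas~\ref{lem:mean} and~\ref{lem:dkw}, there is an absolute constant $C_2\ge1$ such
that a trial of either kind with $m\ge C_2/\psi$ rejects with probability at least
$1/2$. Considering the least such power of two $m$ shows that
\[
\sum_{m\le Q}\frac Qm\,\one[m\ge C_2/\psi]\ge\frac{Q\psi}{2C_2}-1 .
\]
Take the class or probe given by \eqref{eq:cases}. The law of $\psi$ does not depend on
$m$, and $Q\,\E\psi\ge L^{c_1}/\poly(L)$. So the rejection probabilities of its trials
sum to at least $2$ when $c_1$ is large. The trials are independent, and therefore the
algorithm accepts with probability at most $e^{-2}<1/3$. \qed

\subsection{Uniformity Tester for Arbitrary Alphabets}

Taking $q$ to be uniform gives the following special case.

\begin{theorem}
For every finite $\Sigma$, uniformity of a distribution over $\Sigma^n$ can be tested
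with $\OhT(\sqrt n/\epsilon^2)$ subcube conditional samples, with no dependence on
$|\Sigma|$.
\end{theorem}

\section{Conclusion}

Identity testing with subcube conditioning has sample complexity
$\widetilde\Theta(\sqrt n/\epsilon^2)$ over every alphabet with at least two letters.
Up to logarithmic factors, no known distribution is harder to test than the uniform
distribution over $\{0,1\}^n$. We have not optimized the power of $\log(n/\epsilon)$,
and we do not know whether it can be removed. The result concerns the number of
queries and makes no claim about running time. The restriction relies on knowing $q$,
so the argument does not cover two unknown distributions.

\end{document}
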